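\documentclass{amsart}
\usepackage{amsthm,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\ba}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Equations solvable in hypergeometric functions]{A classification of linear differential equations solvable in hypergeometric functions}
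\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which linear differential equations with rational coefficients can be solved by hypergeometric functions, when all functions ${}_pF_q$, algebraic operations, integration and arbitrary nesting are allowed. The arguments of the hypergeometric functions can always be taken to be algebraic functions of computably bounded degree. It follows that solvability is decidable over $\overline{\QQ}(x)$, for equations of any order and with any singularities. For second order Fuchsian equations we obtain an extension of Klein's theorem: a solvable equation either has Liouvillian solutions, or is equivalent to a rational pull-back of a Gauss equation or of an equation from one finite list. The main tool is a dichotomy for the algebraic transformations of a hypergeometric equation into itself. Either they all preserve a common function, or the equation comes from an arithmetic Fuchsian group.
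\end{abstract}

\maketitle

\section{Context and overview}
\label{sec:intro}

The hypergeometric equations
\begin{equation}\label{eq:hpg}
\prod_{i=1}^n(\vartheta-\alpha_i)\,y=z\prod_{j=1}^m(\vartheta-\beta_j)\,y,
\qquad \vartheta=z\frac{d}{dz},\quad n\ge\max(m,1),
\end{equation}
have among their solutions the exponential, the logarithm and, after a substitution $z\mapsto\pm z^{\pm1}$, all convergent series ${}_pF_q$. The case $n=m=2$ is the Gauss equation. The simplest Fuchsian equation outside this family is Heun's equation
\begin{equation}\label{eq:heun}
Y''+\left(\frac{c}{x}+\frac{d}{x-1}+\frac{a+b-c-d+1}{x-t}\right)Y'
+\frac{ab\,x-q}{x(x-1)(x-t)}\,Y=0.
\end{equation}
Some Heun functions have the form $\theta(x)\,y(\varphi(x))$, where $y$ is a Gauss function, $\varphi$ is rational and $\theta$ is a product of powers. Vidunas and Filipuk \cite{VF} classified such reductions with a free parameter. They found $48$ Belyi coverings $\varphi$, apart from the cyclic and dihedral cases.

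These are not the only ways to express a Heun function. For example, the uniformizing equation of the Fricke group $\Gamma_0(5)^+$ is a Heun equation with the exponent differences $\frac12,\frac12,\frac12,0$. It is solved by Gauss functions whose argument is a quadratic irrationality in $x$. One may also think of using several hypergeometric functions of higher order, or of substituting them into each other.

The aim of this article is to settle the reduction problem in that generality, and for all linear differential equations. We say that a function has a \emph{closed form} if it lies in a tower of differential fields
\begin{equation}\label{eq:tower}
\CC(x)=K_0\subset K_1\subset\dots\subset K_N,
\end{equation}
all with the constant field $\CC$, where each $K_{i+1}$ is obtained from $K_i$ in one of the following ways:
\begin{itemize}
\item[(i)] by an algebraic extension;
\item[(ii)] by adjoining an antiderivative of an element of $K_i$;
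\item[(iii)] by adjoining the solutions of $u^*H$ and their derivatives, where $H$ is an equation (\ref{eq:hpg}) and $u^*H$ is its pull-back along a non-constant $u\in K_i$.
\end{itemize}
The class contains the Liouvillian functions and is closed under composition. Inverse functions and hypergeometric functions of several variables are not among the allowed operations. An equation is \emph{solvable in closed form} if all its solutions have a closed form.

We prove that nesting never helps (Theorem \ref{th:criterion}), that the algebraic arguments have bounded degree (Theorem \ref{th:bounds}), and that \emph{solvability in closed form is decidable} (Theorem \ref{th:decide}). For second order Fuchsian equations, all reductions come from rational pull-backs of the Gauss equations and of finitely many further equations (Theorem \ref{th:klein}). No estimate of the running time is claimed.

For Liouvillian functions, the decision problem was solved by Kovacic \cite{Kov} and Singer \cite{Si81}. Singer \cite{Si85} also characterized the equations solvable by means of arbitrary second order equations. For hypergeometric functions, much is known when the shape of the answer is prescribed. Heun reductions with rational arguments are classified in \cite{Maier,VF,vHV}, Bessel type solutions are found in \cite{vHY}, and effective algorithms for Gauss type solutions, without a proof of completeness, are given in \cite{IvH}. In the other direction, Bouw and M\"oller \cite{BM} and Fres\'an, Lam and Qin \cite{FLQ} exhibit second order equations of geometric origin that are not algebraic pull-backs of hypergeometric equations. The latter authors also treat polynomial expressions in such pull-backs. We know of no earlier decision procedure for the general problem, even for order two. The obstacle is that the degree of an algebraic argument is not limited by the Hurwitz formula, as the modular equations show.

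Several ingredients are adapted from earlier work. The elimination of nested arguments uses the method of differential forms of Ax \cite{Ax}, in the spirit of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. The comparison of simple factors of Galois groups is as in \cite{Si85,FLQ}. The notion of a core and the dichotomy with arithmetic groups are modelled on S.~Mochizuki's treatment \cite{SMo} of \'etale correspondences, which rests on Margulis' commensurator theorem. Our correspondences may be ramified, and our monodromy groups need not be discrete. Generalized Jacobians are used as by Hrushovski and Itai \cite{HI}, and the Gelfond--Schneider theorem as by Simpson \cite{Sim93}.

The plan is as follows. Section \ref{sec:blocks} introduces the simple constituents of an equation, called blocks, and describes their behavior under pull-backs. Section \ref{sec:main} states the main results and proves them in three steps. Section \ref{sec:second} specializes them to second order equations and relates them to the list in \cite{VF}. Section \ref{sec:cores} proves the dichotomy on which the degree bounds depend.

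\section{Pull-backs and blocks}
\label{sec:blocks}

We identify linear differential equations with connections, and refer to \cite{vdPS} for differential Galois theory. Let $\Alg$ be the algebraic closure of $\CC(x)$. By a \emph{function field} we mean a finitely generated extension $F\ne\CC$ of $\CC$ inside $\Alg$. Its smooth projective curve is denoted by $C_F$.

The Galois group of an equation $L$ over $\Alg$ is connected. Consider its Lie algebra modulo the radical. Each simple factor $\fg$ of this quotient is a representation of the Galois group, so it defines a connection over $\Alg$ with a horizontal Lie bracket. We call these connections the \emph{blocks} of $L$. The Galois group of a block is the adjoint group of $\fg$. An equation has no blocks if and only if all its solutions are Liouvillian. A second order equation without Liouvillian solutions has one block, formed by the traceless endomorphisms. A block is \emph{hypergeometric} if it is isomorphic to a block of $u^*H$, for some equation $H$ of the form (\ref{eq:hpg}) and some non-constant $u\in\Alg$.

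Blocks are irreducible, and an invariant map $\Lambda^2\fg\to\fg$ is unique up to a scalar. Hence two isomorphic blocks are related by \emph{exactly one} isomorphism preserving the bracket. Put
\[
S(\bb)=\{\sigma\in\Aut(\Alg/\CC):\sigma^*\bb\cong\bb\}.
\]
We say that $\bb$ \emph{descends} to a function field $F$ if $\Gal(\Alg/F)\subset S(\bb)$. By the uniqueness just noted, this means that $\bb$ has a \emph{model} over $F$, that is, a meromorphic connection with a bracket on $C_F$. The model is unique. A point of $C_F$ is \emph{singular} if the model is not holomorphic there in any basis. It does not depend on $F$ whether the model is Fuchsian or irregular, nor whether all its local exponents are rational.

The \emph{size} $s(F)$ of an irregular model is the sum of its irregularities at all points. For a Fuchsian model we put
\[
s(F)=2g-2+\sum_{P\in C_F}\left(1-\frac1{\nu_P}\right),
\]
where $g$ is the genus of $C_F$ and $\nu_P\in\{1,2,\dots,\infty\}$ is the order of the local monodromy at $P$.

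\begin{lemma}\label{lem:size}
Suppose that a block descends to $F'\subset F$, and let $d=[F:F']$.
\begin{enumerate}
\item[(a)] We have $s(F)\ge d\,s(F')$ and $s(F')\ge 1/42$.
\item[(b)] If the block is Fuchsian and $C_F$ is a sphere with three singular points, then so is $C_{F'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The irregularity is a positive integer, and is multiplied by $d$ under the pull-back. Consider a Fuchsian block. A point with the branching order $e$ above a point of order $\nu$ has the order $\nu/\gcd(e,\nu)\ge\nu/e$. The Hurwitz formula then gives $s(F)\ge d\,s(F')$. The monodromy is Zariski dense in the Galois group, so it is not virtually abelian. Hence the orbifold $(C_{F'},\nu)$ is hyperbolic, and $s(F')\ge1/42$.

In (b), the curve $C_{F'}$ is a sphere with at least three singular points. Suppose that it has at least four, so that $d\ge2$, and let $k$ be their largest order. Then $s(F')\ge\frac12-\frac1k$ and $s(F)\le1-\frac3k$. By (a), this forces $k=\infty$, $d=2$, the orders $2,2,2,\infty$ on $C_{F'}$, and the orders $\infty,\infty,\infty$ on $C_F$. But only two points can lie above the point of infinite order.
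\end{proof}

\begin{lemma}\label{lem:normal}
A hypergeometric block $\ba$ is a block of $u^*H$, where $u\in\Alg$ and $H$ has the following properties.
\begin{enumerate}
\item[(a)] It is irreducible of order $n\le\max(9,\dim\ba)$, it has at most three blocks, and the real parts of its parameters lie in $[0,1)$.
\item[(b)] If $\ba$ is Fuchsian, then $n=m$ and $H$ has one block. Thus $\ba$ descends to $\CC(u)$ with three singular points. If moreover $\dim\ba=3$, then $H$ is a Gauss equation.
\item[(c)] If $\ba$ is Fuchsian with rational exponents, then the parameters of $H$ are rational.
\end{enumerate}
\end{lemma}

\begin{proof}
A block of a connection is a block of one of its composition factors. We use the following results of Beukers--Heckman \cite{BH} and Katz \cite[Ch.~3, in particular Theorems 3.5.8 and 3.6]{KaESDE}. The composition factors of (\ref{eq:hpg}) are hypergeometric or of rank one. An irreducible equation (\ref{eq:hpg}) depends, up to isomorphism, only on its parameters modulo $\ZZ$. It satisfies one of three conditions:
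\begin{itemize}
\item It is induced from a hypergeometric equation of lower order by a covering $z\mapsto cz^d$.
\item Its Galois group over $\Alg$ is abelian.
\item The derived group $G'$ of this Galois group acts irreducibly. It equals $\mathrm{SL}_n$, $\mathrm{Sp}_n$ or $\mathrm{SO}_n$, except in some cases with $m<n\le9$, where it has at most three simple factors.
\end{itemize}
In the first case the blocks are pull-backs of blocks of lower order equations, and in the second case there are none. This proves (a).

If $n>m$, the blocks descend to an unramified covering of $\CC^*$ and have no singular points on it. They cannot be Fuchsian, since the fundamental group is abelian. Let $n=m$. There is one block unless $G'=\mathrm{SO}_4$. In that case the local monodromy at $z=1$ is a pseudo-reflection normalizing $\mathrm{SO}_4$. It is therefore an orthogonal reflection, and it interchanges the two simple factors. The two blocks descend to the double covering branched at $z=1$ and at one of $0,\infty$, and they are non-singular above $z=1$. So each lives on a sphere with three singular points. The monodromy of a $3$-dimensional Fuchsian block on such a sphere lies in $\mathrm{PGL}_2(\CC)$ and lifts to an irreducible representation of rank two. By Riemann's theorem, the block is that of a Gauss equation. This proves (b).

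In (c), only scalars centralize $G'$. Hence the local monodromies of $H$ are quasi-unipotent up to scalars. At $0$, $\infty$ and $1$ this says that $\alpha_i-\alpha_j$, $\beta_i-\beta_j$ and $\sum\alpha_i-\sum\beta_j$ are rational. Multiplication of $y$ by a power of $z$ makes all parameters rational and does not change the block.
\end{proof}

A \emph{core} of $\bb$ is a function field to which $\bb$ descends, and which is contained in every other such field. A core exists if and only if $S(\bb)$ fixes a non-constant function. Indeed, $S(\bb)$ contains some $\Gal(\Alg/F)$. If its fixed field $F_0$ is not $\CC$, then $F_0\subset F$ is a function field, and $S(\bb)=\Gal(\Alg/F_0)$ by Galois theory.

Modular equations show that a core need not exist. Let $B$ be a quaternion algebra over a totally real field $E$, split at exactly one real place. It defines a commensurability class of arithmetic Fuchsian groups $\Lambda\subset B^\times/E^\times$, acting on the upper half plane $\HH$. A block $\bb$ is of \emph{Shimura type} if, for some such $B$, the union of the function fields $F_\Lambda$ of the curves $\Lambda\backslash\HH$ embeds into $\Alg$ so that:
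\begin{itemize}
\item $\bb$ descends to each $F_\Lambda$, with the monodromy $\Lambda\to\mathrm{PGL}_2(\CC)$ induced by one fixed embedding $E\to\CC$;
\item every function field to which $\bb$ descends contains some $F_\Lambda$.
\end{itemize}
The following dichotomy is proved in \S\ref{sec:cores}, independently of \S\S\ref{sec:main}--\ref{sec:second}.

\begin{theorem}\label{th:core}
A hypergeometric block has a core or is of Shimura type.
\end{theorem}

\section{Main result: Reduction and decision}
\label{sec:main}

\begin{theorem}\label{th:criterion}
A linear differential equation over $\CC(x)$ is solvable in closed form if and only if all its blocks are hypergeometric.
\end{theorem}

\begin{theorem}\label{th:bounds}
There is an absolute constant $c$ with the following property. Let a hypergeometric block $\ba$ descend to $F$, and put $s=\max(1,s(F))$. Then $H$ and $u$ in Lemma {\rm\ref{lem:normal}} can be chosen so that
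\[
[F(u):F]\le c\,(\dim\ba+s),\qquad [F(u):\CC(u)]\le c\,s^2.
\]
\end{theorem}

\begin{theorem}\label{th:decide}
There is an algorithm that decides whether a given linear differential equation over $\overline{\QQ}(x)$ is solvable in closed form.
\end{theorem}

The three theorems are proved in three steps.

{\bf Step 1} shows that a block can be solved only by a hypergeometric function with an algebraic argument. The idea is to differentiate along all derivations of the fields $K_i$, and not only along $d/dx$.

{\bf Step 2} bounds the degree of that argument, by comparing both equations with their common core.

{\bf Step 3} bounds the gauge transformation. The question then becomes a statement about finitely many complex numbers.

\subsection{Step 1: Removal of nested arguments}
\label{subsec:step1}

Suppose that all blocks of $L$ are hypergeometric. After adjoining the solutions of the corresponding equations $u^*H$, the identity component of the Galois group of $L$ becomes solvable. By the Lie--Kolchin theorem, $L$ is then solved by algebraic extensions, integrals and exponentials. So it is solvable in closed form.

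For the converse, we replace each field in (\ref{eq:tower}) by its algebraic closure. Then $K_0=\Alg$, and $K_{i+1}$ is the algebraic closure of a Picard--Vessiot extension of $K_i$. Let $K$ be one of these fields, and let $D$ be its derivation. The space $\Omega^1_K$ of K\"ahler differentials over $\CC$ has finite dimension. The Lie derivative along $D$ makes it a differential module.

\begin{lemma}\label{lem:unip}
The module $\Omega^1_K$ is a successive extension of trivial modules.
\end{lemma}

\begin{proof}
For $K_0$, the form $dx$ is horizontal. Let $K_{i+1}$ be algebraic over $K_i(Y)$, where $Y$ is a fundamental matrix with $DY=AY$. The quotient of $\Omega^1_{K_{i+1}}$ by $K_{i+1}\otimes\Omega^1_{K_i}$ is spanned by the entries of $Y^{-1}dY$. Their Lie derivatives are the entries of $Y^{-1}(dA)Y$, which vanish in the quotient. The lemma follows by induction.
\end{proof}

Let $\nabla\colon M\to M\otimes\Omega^1_K$ be an integrable connection. It has a Tannakian Galois group $G(M)$. The differential module $(M,\nabla_D)$ has a Galois group $G_D(M)\subset G(M)$.

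\begin{lemma}\label{lem:levi}
If $G=G(M)$ is connected and semisimple, then a maximal reductive subgroup $R$ of $G_D(M)$ is normal in $G$.
\end{lemma}

\begin{proof}
Let $V$ be an irreducible representation of $G$, viewed as an integrable connection. Choose a simple $D$-submodule $W\subset V$. Let $P$ be the largest $D$-submodule whose composition factors are all isomorphic to $W$. Then $V/P$ has no submodule isomorphic to $W$.

The connection induces a $K$-linear map $P\to(V/P)\otimes\Omega^1_K$. It commutes with $D$, because integrability implies that $\nabla$ commutes with the Lie derivative. By Lemma \ref{lem:unip}, the target is a successive extension of copies of $V/P$, so it has no submodule isomorphic to $W$. Hence the map is zero. Thus $P$ is stable under $\nabla$, and $P=V$.

It follows that $V$ is isotypic under $R$, so the space of $R$-invariants in $V$ is $0$ or $V$. Consequently, the regular functions on $G$ that are invariant under right translation by $R$ are invariant under all conjugates of $R$. As $G/R$ is affine, these functions separate the cosets. Hence $R$ is normal.
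\end{proof}

We need one more observation. Let $K'\subset K$ be an algebraically closed subfield containing $\CC$. It is the field of constants for the derivations of $K$ over $K'$. Therefore subconnections and morphisms of connections defined over $K'$ descend from $K$ to $K'$. In particular, base change to $K$ does not alter the group $G(M)$.

Now let $\ba$ be a block whose solutions lie in $K_N$; this holds for every block of an equation solvable in $K_N$. Let $G_\ba$ be its simple adjoint Galois group over $\Alg$. The $D$-Galois group of $\ba$ over $K_{i+1}$ is normal in that over $K_i$. So there is an index $i$ such that this group is $G_\ba$ over $K=K_i$ and trivial over $K_{i+1}$. Then $G_\ba$ is a quotient of the Galois group of that step. The step is therefore of type (iii), for some $H$ and $u\in K$.

Let $\bb_1,\dots,\bb_k$ be the blocks of $u^*H$ over the algebraic closure of $\CC(u)$. Extend them and $\ba$ to integrable connections over $K$, and put
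\[
M'=\bb_1\oplus\dots\oplus\bb_k,\qquad M=\ba\oplus M'.
\]
The kernel of $G_D(u^*H)\to G_D(M')$ is solvable, so it maps trivially to $G_\ba$. Hence the projection
\begin{equation}\label{eq:proj}
G_D(M)\longrightarrow G_D(M')
\end{equation}
is injective.

Suppose that $\ba$ is not isomorphic to any $\bb_j$ as an integrable connection. By Goursat's lemma, $G(M)=G_\ba\times G(M')$. The group $R$ of Lemma \ref{lem:levi} is normal in this product and surjects onto $G_\ba$. So it contains $G_\ba\times1$, contrary to the injectivity of (\ref{eq:proj}). Thus $\ba\cong\bb_j$ for some $j$.

This isomorphism holds on an algebraic variety on which $x$ and $u$ are rational functions. If $x$ and $u$ were algebraically independent, we could restrict it to a curve on which $x$ is constant and $u$ is not. Then $\bb_j$ would become trivial over an algebraic extension of $\CC(u)$, which is impossible. Hence $u\in\Alg$. The isomorphism descends to $\Alg$ by the observation above, and $\ba$ is hypergeometric. This proves Theorem \ref{th:criterion}.

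\subsection{Step 2: Degree of the algebraic argument}
\label{subsec:step2}

Choose $H$ and $u$ as in Lemma \ref{lem:normal}. Since $H$ has at most three blocks, $\ba$ descends to an extension $F_H$ of $\CC(u)$ of degree at most $3$. In the Fuchsian case we may take $F_H=\CC(u)$, and $s(F_H)\le1$. In the irregular case $s(F_H)\le3\dim\ba$, because $H$ has one irregular point and its slopes are at most $1$.

Suppose first that $\ba$ has a core $F_0$. Then $F_0\subset F\cap F_H$, and Lemma \ref{lem:size} gives
\[
[F(u):F]\le[F_H:F_0]\le126\dim\ba,\qquad
[F(u):\CC(u)]\le3\,[F:F_0]\le126\,s.
\]

Otherwise $\ba$ is of Shimura type, by Theorem \ref{th:core}. The field $\CC(u)$ contains some $F_\Delta$, and $\Delta$ is a triangle group by Lemma \ref{lem:size}(b). By Takeuchi \cite{Tak} there are only finitely many arithmetic triangle groups. So there are finitely many possible algebras $B$, and constants depending only on $B$ are absolute. Let $B^\times_+$ consist of the elements of totally positive norm. For any conjugate $\Delta'$ of $\Delta$ under $B^\times_+$, the model of $\ba$ over $F_{\Delta'}$ is the block of a Gauss equation. We may thus take for $u$ a suitable generator of $F_{\Delta'}$, and it remains to choose $\Delta'$.

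The field $F$ contains $F_\Lambda$ for a maximal group $\Lambda$. By Borel \cite{Bor}, $\Lambda$ is the normalizer $N(\Ord)$ in $B_+^\times/E^\times$ of an Eichler order $\Ord$ of square-free level. Let $\mathfrak p_1,\dots,\mathfrak p_r$ be the primes dividing the level, and let $\Ord_0$ be one of the $2^r$ maximal orders containing $\Ord$. The group $\Lambda$ permutes these orders, so $\Lambda\cap N(\Ord_0)$ has index at most $2^r$ in $\Lambda$. By strong approximation, its index in $N(\Ord_0)$ is $\prod(\mathrm N\mathfrak p_i+1)$. Therefore
\[
s(F_\Lambda)\ge\frac1{42}\prod_{i=1}^r\frac{\mathrm N\mathfrak p_i+1}{2}.
\]
Every factor exceeds $1$, and is at least $2$ unless $\mathrm N\mathfrak p_i=2$. Hence $2^r\le c_1\,s(F_\Lambda)\le c_1s$ for an absolute constant $c_1$.

The groups $N(\Ord_0)$ fall into finitely many $B_+^\times$-conjugacy classes, and each of them is commensurable with $\Delta$. So we can choose $\Delta'$ with $[\Lambda:\Lambda\cap\Delta']\le c_2s$, for an absolute $c_2$. Then $[F(u):F]\le c_2s$. Comparing areas, we also get
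\[
[F(u):\CC(u)]\le[F:F_\Lambda]\,[\Delta':\Lambda\cap\Delta']
\le[F:F_\Lambda]\cdot42\,c_2s\cdot s(F_\Lambda)\le42\,c_2s^2.
\]
This proves Theorem \ref{th:bounds}.

\subsection{Step 3: The algorithm}
\label{subsec:step3}

Let $L$ be given over $\overline{\QQ}(x)$. One can compute its composition factors \cite{vdPS}, and then the Galois group and the Picard--Vessiot extension of their direct sum \cite{CS}. This yields the blocks of $L$, as explicit connection matrices over a finite extension of $\overline{\QQ}(x)$. By Theorem \ref{th:criterion}, it suffices to decide whether one such block $\ba$, over a field $F$, is hypergeometric. The genus of $C_F$ and the poles of the matrix give a computable upper bound for $s(F)$.

We look for $H$, $u$ and a non-zero horizontal map
\begin{equation}\label{eq:gauge}
g\colon\ba\longrightarrow\End(u^*H)
\end{equation}
over $\Alg$. Such a map is injective, since $\ba$ is irreducible. If it exists, the solutions of $\ba$ have a closed form, and $\ba$ is hypergeometric by Step 1. Conversely, if $\ba$ is hypergeometric, then $g$ exists with $H$ and $u$ as in Theorem \ref{th:bounds}. It is defined over the field $F'=FF_H$, whose degrees over $F$ and over $\CC(u)$ are computably bounded. We show that in this situation the entries of $g$ have computably bounded degree as functions on $C_{F'}$.

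Say that a system is in \emph{normal form} at a point if, in a possibly ramified local parameter $t$, it reads
\[
t\,\frac{dY}{dt}=(Q+R)\,Y.
\]
Here $Q$ is diagonal with entries in $t^{-1}\CC[t^{-1}]$, and $R$ has entries in $\CC[[t]]$ and commutes with $Q$. Normal forms are preserved by ramification and by tensor operations. A formal Laurent series solution lies in the kernel of $Q$, and its order is an eigenvalue of $R(0)$.

For $\ba$, a normal form and the order of the formal gauge transformation leading to it can be computed at each pole \cite[Ch.~3]{vdPS}. For $H$ we need bounds that are uniform in the parameters. In the basis $\vartheta^ky$, $0\le k<n$, the system has a simple pole at each regular singular point, so it is already in normal form. If $d=n-m>0$, put $w=z^{1/d}$ and use at infinity the basis $w^{-\max(0,k-m)}\vartheta^ky$. The system becomes
\[
\vartheta Y=\bigl(wA_0+O(1)\bigr)Y,
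\]
where $A_0$ is diagonalizable, with the eigenvalue $0$ of multiplicity $m$ and $d$ simple non-zero eigenvalues. A gauge transformation in $\mathrm{GL}_n(\CC[[1/w]])$ splits it according to these eigenvalues and brings it to normal form. At all these points, the eigenvalues of $R(0)$ are linear expressions in the parameters, with rational coefficients depending only on $n,m$. By Lemma \ref{lem:normal}(a), their real parts are computably bounded.

The poles of $g$ lie above the poles of the matrix of $\ba$ or above $u=0,1,\infty$. By the last two paragraphs, the order of each pole is at most a computable constant times the sum of the branching orders of $C_{F'}$ over $C_F$ and over the $u$-line. Summing over the points gives the required bound.

There are finitely many choices of $(n,m)$. The field $F'$ is generated over $\CC(x)$ by functions of bounded degree. Hence it has a primitive element $v$ whose minimal polynomial has computably bounded degrees in $x$ and $v$. The function $u$, the entries of $g$ and a fixed generator of $F$ are rational expressions in $x,v$ of computably bounded degree. We regard the coefficients of all these polynomials, and the parameters of $H$, as complex unknowns. We drop the restriction on the real parts, since any map (\ref{eq:gauge}) suffices. The existence of (\ref{eq:gauge}) within these bounds is then a first order statement about the field $\CC$, with algebraic coefficients. Quantifier elimination decides it. This proves Theorem \ref{th:decide}.

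\section{The second order equations}
\label{sec:second}

Two second order equations over $\CC(x)$ are \emph{projectively equivalent} if they are related by a transformation $y\mapsto\theta\,(r_0y+r_1y')$ with rational $r_0$, $r_1$, $\theta'/\theta$. For equations without Liouvillian solutions, this is the same as an isomorphism over $\CC(x)$ of the models of their blocks. If one non-zero solution of a second order equation has a closed form, then all do, by reduction of order.

\subsection{An extension of Klein's theorem}

Klein's theorem says that second order equations with finite projective monodromy are rational pull-backs of Gauss equations. Here is the counterpart for all closed forms.

\begin{theorem}\label{th:klein}
There is a finite set $\mathcal E$ of second order Fuchsian equations with the following property. Let $L$ be a second order Fuchsian equation over $\CC(x)$ without Liouvillian solutions. Then $L$ is solvable in closed form if and only if it is projectively equivalent to the pull-back, along a rational function, of a Gauss equation or of an equation in $\mathcal E$. In that case:
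\begin{enumerate}
\item[(a)] $L$ is solved by a Gauss equation whose argument has absolutely bounded degree over $\CC(x)$.
\item[(b)] If $L$ has a logarithmic singularity, the degree can be taken to be at most $8$.
\item[(c)] If $L$ has an irrational exponent difference, the argument can be taken rational.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L$ be solvable in closed form. Its block $\ba$ descends to $\CC(x)$, and is hypergeometric by Theorem \ref{th:criterion}.

Suppose that $\ba$ has a core. The core lies in $\CC(x)$, so it equals $\CC(\varphi)$ for a rational function $\varphi$. It also lies in the field $\CC(u)$ of Lemma \ref{lem:normal}(b), so it has three singular points by Lemma \ref{lem:size}(b). The model over $\CC(\varphi)$ is thus the block of a Gauss equation. By uniqueness of models, $L$ is projectively equivalent to the pull-back of that equation.

Otherwise $\ba$ is of Shimura type, and its exponents are rational. The field $\CC(x)$ contains $F_\Lambda$ for a maximal arithmetic group $\Lambda$, which must have genus zero. As in \S\ref{subsec:step2}, $\Lambda$ is commensurable with a triangle group. There are only finitely many conjugacy classes of maximal arithmetic Fuchsian groups of genus zero \cite{LMR}. For each of them that is commensurable with a triangle group, and for each embedding $E\to\CC$, we put into $\mathcal E$ one Fuchsian equation with the corresponding projective monodromy. These equations have hypergeometric blocks, so they are solvable in closed form. This gives the equivalence, as well as (a) and (c).

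If $L$ has a logarithmic singularity, then $\Lambda$ has a cusp. By Helling \cite{Hel}, it is conjugate to the extension $\Gamma_0(N)^+$ of $\Gamma_0(N)$ by all Atkin--Lehner involutions, with $N$ square-free. Genus zero implies $N\le119$; see \cite{Cum}. So $N$ has at most three prime factors, and the modular function $j$ has degree at most $2^3$ over $F_\Lambda$.
\end{proof}

\begin{remark*}
The set $\mathcal E$ cannot be omitted. The group $\Gamma_0(5)^+$ of \S\ref{sec:intro} is maximal and is not a triangle group. Its uniformizing equation therefore descends to no proper subfield of $\CC(x)$, and is not a rational pull-back of a Gauss equation.
\end{remark*}

\subsection{Heun equations}

Theorem \ref{th:klein} shows how far the classification in \cite{VF} accounts for all closed forms of Heun functions.

\begin{corollary}\label{cor:heun}
Consider a Heun equation {\rm(\ref{eq:heun})} without Liouvillian solutions, whose four local monodromies are projectively non-trivial. Suppose that it has a non-zero solution in closed form. Then it is projectively equivalent to the pull-back of a Gauss equation, or of an equation in $\mathcal E$, along a rational function $\varphi$ of degree at most $84$.

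If some exponent difference is irrational, then the first case applies, and $\varphi$ is either one of the $48$ Belyi coverings of \cite{VF}, up to M\"obius transformations and complex conjugation, or a covering of degree at most $6$.
\end{corollary}

\begin{proof}
The block has size at most $2$ over $\CC(x)$, so $d=\deg\varphi\le84$ by Lemma \ref{lem:size}. If an exponent difference is irrational, the projective local monodromies of the Gauss equation have orders $k,\ell,\infty$, and its block has the size $s=1-1/k-1/\ell\ge1/6$.

Let $P$ be a point of the $x$-line. Let $\theta_P$ be the branching order of $\varphi$ at $P$ divided by the order of the local monodromy at $\varphi(P)$. At a non-singular point, $\theta_P$ is a positive integer. Let $a$ be the sum of $\theta_P-1$ over the non-singular points. The Hurwitz formula reads
\[
d\,s=2-a-\sum_{P\in\{0,1,t,\infty\}}\theta_P.
\]
So $a\le1$, and $a=1$ implies $d\le6$. If $a=0$, then $\varphi$ is a Belyi covering. It pulls back the Gauss equation with the exponent differences $1/k,1/\ell,\alpha$ to a Heun equation for general $\alpha$. Here $k,\ell>1$ and $(k,\ell)\ne(2,2)$. These parametric transformations are the ones classified in \cite{VF}.
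\end{proof}

\section{Existence of cores}
\label{sec:cores}

This section proves Theorem \ref{th:core}. The idea is to attach to a block an object that all of $S(\bb)$ must preserve. It is a pluri-differential if the block is irregular or has an irrational exponent, and the image of a period map otherwise.

We use the following description of $S(\bb)$. Suppose that $\bb$ descends to $F$, and let $\sigma\in S(\bb)$. The curve $Z$ of the compositum of $F$ and $\sigma F$ has two finite maps $\pi_1,\pi_2\colon Z\to C_F$, with $\pi_1^*\bb\cong\pi_2^*\bb$. A function or a differential $f$ on $C_F$ is fixed by $\sigma$ if and only if $\pi_1^*f=\pi_2^*f$.

\subsection{Principal lemmas}

\begin{lemma}\label{lem:aut}
If $\bb$ descends to $F$, then only finitely many automorphisms of $C_F$ preserve the model up to isomorphism.
\end{lemma}

\begin{proof}
Such automorphisms preserve the set of singular points. If there are infinitely many, then $C_F$ is a torus without singular points or a sphere with at most two. The monodromy is then abelian, so the model is irregular. Thus $C_F$ is a sphere with a coordinate $z$, with an irregular point at $\infty$ and no singular points outside $\{0,\infty\}$. A subgroup of finite index consists of maps $z\mapsto cz+b$, where $b=0$ if $0$ is singular.

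Let $\rho>0$ be the largest slope at $\infty$. The exponential factors at $\infty$ form a finite set of Puiseux polynomials with positive exponents, and the automorphisms permute them. The leading terms $\lambda z^\rho$ show that $c$ takes only finitely many values. So there are infinitely many translations, and $\infty$ is the only singular point.

The Euler characteristic of the de Rham cohomology of the model on the affine line is the rank minus the irregularity. It is not positive, as there are no horizontal sections. Hence the average of the slopes is at least $1$. The exponential torus fixes a non-zero vector of the adjoint representation, so one slope is $0$. Therefore $\rho>1$. A translation by $b$ now changes the coefficient of $z^{\rho-1}$ in an exponential factor $\lambda z^\rho+\cdots$ by $\lambda\rho b$. This is possible for only finitely many $b$, a contradiction.
\end{proof}

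\begin{lemma}\label{lem:diff}
If $S(\bb)$ fixes a non-zero element $q$ of $(\Omega^1_\Alg)^{\otimes k}$ with $k\ge1$, then $\bb$ has a core.
\end{lemma}

\begin{proof}
Write $q=\omega^{k}$ with $\omega\in\Omega^1_\Alg$. The stabilizer $S_1$ of $\omega$ has finite index in $S(\bb)$. By the theory of generalized Jacobians \cite[Ch.~V]{Ser}, we have $\omega=a^*\eta$, where $\eta$ is an invariant form on a connected commutative algebraic group $J$ and $a\in J(\Alg)$. Divide $J$ by the largest connected subgroup on which $\eta$ vanishes. After that, any $b\in J(\Alg)$ with $b^*\eta=0$ lies in $J(\CC)$. For otherwise $b$ describes a curve on which $\eta$ vanishes, and $\eta$ vanishes on the connected subgroup generated by the differences of its points.

For $\sigma\in S_1$ we have $(\sigma a-a)^*\eta=0$. Hence $\sigma\mapsto\sigma a-a$ is a homomorphism $S_1\to J(\CC)$. Its kernel $S_2$ fixes the coordinates of $a$, which are not all constant. It also contains $\Gal(\Alg/F)$ for any $F$ over which $\bb$ and $a$ are defined. By Galois theory, $S_2=\Gal(\Alg/F_2)$ for a function field $F_2$, and $\bb$ descends to $F_2$.

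The group $S_1/S_2$ acts faithfully on $C_{F_2}$ and preserves the model. It is finite by Lemma \ref{lem:aut}. So a non-constant element of $F_2$ has a finite orbit under $S(\bb)$. Some elementary symmetric function of this orbit is a non-constant invariant.
\end{proof}

\subsection{Irregular blocks and irrational exponents}

We recall a result of non-abelian Hodge theory. It is due to Simpson \cite{Sim90} in the Fuchsian case; for the general case see \cite{Sab,BB,TMo}. An irreducible meromorphic connection on a compact curve has a good wild harmonic metric adapted to its Deligne--Malgrange filtration. The metric is unique up to a constant, and these properties are preserved by finite pull-backs. The coefficients of the characteristic polynomial of the associated Higgs field are meromorphic pluri-differentials. At a singular point, the eigenvalues of the Higgs field have polar parts
\begin{equation}\label{eq:higgs}
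\frac12\,dQ+\frac{i}{2}\,(\operatorname{Im}\alpha)\,\frac{dt}{t},
\end{equation}
up to signs, where $Q$ runs over the exponential factors and $\alpha$ over the corresponding exponents.

\begin{proposition}\label{prop:irr}
A block that is irregular, or is Fuchsian with an irrational exponent, has a core.
\end{proposition}

\begin{proof}
Suppose first that $\bb$ is irregular or has a non-real exponent. By (\ref{eq:higgs}), its Higgs field is not nilpotent. So the characteristic polynomial has a non-zero coefficient $q$ of positive weight. A block remains irreducible on every covering. Hence, for $\sigma\in S(\bb)$, the isomorphism $\pi_1^*\bb\cong\pi_2^*\bb$ identifies the harmonic metrics up to a constant, and identifies the Higgs fields. Thus $\sigma q=q$, and Lemma \ref{lem:diff} applies.

Now let $\bb$ be Fuchsian with an irrational exponent $\alpha$. If $e^{2\pi i\alpha}$ is transcendental, choose $\tau\in\Aut(\CC)$ with $|\tau(e^{2\pi i\alpha})|\ne1$, and apply $\tau$ to the monodromy matrices. The Riemann--Hilbert correspondence gives a Fuchsian block $\bb^\tau$ on the same curve, with a non-real exponent. Isomorphisms of Fuchsian connections are isomorphisms of local systems, so $S(\bb^\tau)=S(\bb)$. The first paragraph applies to $\bb^\tau$.

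If $e^{2\pi i\alpha}$ is algebraic, then $\alpha$ is transcendental by the Gelfond--Schneider theorem. Choose $\tau\in\Aut(\CC)$ with $\tau\alpha\notin\RR$, and extend it to $\Alg$. Applying it to the coefficients of the connection gives a block with a non-real exponent and with the stabilizer $\tau S(\bb)\tau^{-1}$. That block has a core, hence so does $\bb$.
\end{proof}

\subsection{Rational exponents}

\begin{proposition}\label{prop:hodge}
Let $\bb$ be a Fuchsian block. Suppose that its local system is a direct summand of $\VV\otimes\CC$, for a polarizable integral variation of Hodge structure $\VV$ on an open subset of a curve. Then $\bb$ has a core or is of Shimura type.
\end{proposition}

\begin{proof}
Pass to a finite covering $C_F$ on which the monodromy group of $\VV$ has a connected Zariski closure, the monodromy group $\Gamma$ of $\bb$ is torsion-free, and all local monodromies are unipotent. Let $C^\circ$ be the complement of the singular points of $\bb$.

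\emph{The period map.} The conjugates $\bb^\tau$, $\tau\in\Aut(\CC)$, of the local system are summands of $\VV\otimes\CC$. So there are finitely many of them, and distinct ones remain distinct on coverings. By uniqueness of bracket-preserving isomorphisms, their direct sum is the complexification of a canonical local system $\LL$ of Lie algebras over $\QQ$. It is a summand of $\VV\otimes\QQ$, so $\Gamma$ preserves a lattice in its fiber. By Goursat's lemma, $\Gamma$ is Zariski dense in the adjoint group of that fiber.

By Deligne \cite[Prop.~1.13]{Del}, each $\bb^\tau$ carries a polarizable complex variation of Hodge structure, unique up to a shift of the bidegree. The bracket spans a one-dimensional space of invariants, so it has a pure Hodge type. Exactly one shift makes this type $(0,0)$. Thus $\LL$ has a unique polarizable variation of Hodge structure compatible with the bracket, and the same is true on every covering.

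Let $G_1,\dots,G_k$ be the non-compact simple factors of the real adjoint group. The group $\Gamma$ is infinite, and is discrete in $G=\prod G_j$. The Hodge gradings of their Lie algebras range over a homogeneous complex manifold $\mathcal D=\prod\mathcal D_j$ of $G$, with compact stabilizers. The period map $\Phi$ from the universal covering of $C^\circ$ to $\mathcal D$ is not constant, since $\Gamma$ fixes no point. The local monodromies at the punctures have infinite order, so the induced map $C^\circ\to\Gamma\backslash\mathcal D$ is proper by Griffiths \cite[\S9]{Gri}. Hence the image of $\Phi$ is a closed irreducible analytic curve $X\subset\mathcal D$. Let $\widetilde X$ be its normalization. The quotient $\Gamma\backslash\widetilde X$ is a Riemann surface of finite type. It is hyperbolic, because its fundamental group maps onto $\Gamma$.

Let $\Sigma$ be the group of automorphisms of the Lie algebra of $G$ that preserve $X$. It is a closed subgroup containing $\Gamma$. For $\sigma\in S(\bb)$, the isomorphism $\pi_1^*\bb\cong\pi_2^*\bb$ induces an isomorphism $\pi_1^*\LL\cong\pi_2^*\LL$, which respects the Hodge structures by their uniqueness. So, locally on $Z$,
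\begin{equation}\label{eq:period}
\Phi\circ\pi_2=g_\sigma\circ\Phi\circ\pi_1
\end{equation}
for an automorphism $g_\sigma$ of the rational Lie algebra. The irreducible curves $g_\sigma X$ and $X$ have a common open piece. Hence $g_\sigma\in\Sigma$.

\emph{The discrete case.} Suppose that $\Sigma$ is discrete. It then acts properly discontinuously on $\widetilde X$, by hyperbolic isometries. The area of $\Gamma\backslash\widetilde X$ is finite, so $\Sigma\backslash\widetilde X$ is an algebraic curve, and $C^\circ$ maps finitely onto it. By (\ref{eq:period}), the rational functions on this curve are fixed by $S(\bb)$. So $\bb$ has a core.

\emph{The non-discrete case.} Otherwise the Lie algebra of $\Sigma$ is non-zero. It is normalized by the Zariski dense group $\Gamma$, so it contains the Lie algebra of some $G_j$. Then $X$ contains a copy of $\mathcal D_j$. As $X$ is an irreducible curve, we get $G_j=\mathrm{PSL}_2(\RR)$ and $X=\HH\times\{\text{point}\}$. That point is fixed by $\Gamma$, so there are no other non-compact factors.

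Consequently the fiber of $\LL$ consists of the traceless elements of a quaternion algebra $B$ over a totally real field $E$, split at exactly one real place. The group $\Gamma$ preserves a lattice and has finite covolume on $\HH$, so it is an arithmetic Fuchsian group. The local system $\bb$ is its adjoint representation for one embedding $E\to\CC$.

Fix a branch of $\Phi$. For $\Lambda$ commensurable with $\Gamma$, the compositions of $\Phi$ with the $\Lambda$-automorphic functions form a subfield $F_\Lambda\subset\Alg$. The block descends to $F_\Lambda$, because the representation extends to $B^\times/E^\times$. Finally, let $\bb$ descend to a function field $F'$. As in (\ref{eq:period}), the monodromy of its model over $F'$ acts on the fiber of $\LL$ and preserves $X=\HH$. Its image $\Lambda$ is commensurable with $\Gamma$, and $\Phi$ is equivariant for it. Hence $F_\Lambda\subset F'$, and $\bb$ is of Shimura type.
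\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{th:core}}]
By Proposition \ref{prop:irr}, we may assume that the block is Fuchsian with rational exponents. By Lemma \ref{lem:normal}, it is a direct summand of $\End(u^*H)$, where $H$ is an irreducible Fuchsian hypergeometric equation with rational parameters. Such an equation is a direct factor of a Gauss--Manin connection \cite[Theorem 8.4.1]{KaRLS}. Its local system is a summand of the complexification of a polarizable integral variation of Hodge structure. The same then holds for the block, and Proposition \ref{prop:hodge} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, On Schanuel's conjectures, \emph{Ann. of Math.} 93 (1971), 252--268.

\bibitem{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989), 325--354.

\bibitem{BB} O. Biquard and P. Boalch, Wild non-abelian Hodge theory on curves, \emph{Compos. Math.} 140 (2004), 179--204.

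\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, A differential approach to Ax--Schanuel, I, arXiv:2102.03384.

\bibitem{Bor} A. Borel, Commensurability classes and volumes of hyperbolic 3-manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 8 (1981), 1--33.

\bibitem{BM} I. Bouw and M. M\"oller, Differential equations associated with nonarithmetic Fuchsian groups, \emph{J. London Math. Soc.} 81 (2010), 65--90.

\bibitem{CS} E. Compoint and M. F. Singer, Computing Galois groups of completely reducible differential equations, \emph{J. Symbolic Comput.} 28 (1999), 473--494.

\bibitem{Cum} C. J. Cummins, Congruence subgroups of groups commensurable with $\mathrm{PSL}(2,\ZZ)$ of genus 0 and 1, \emph{Experiment. Math.} 13 (2004), 361--382.

\bibitem{Del} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

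\bibitem{FLQ} J. Fres\'an, Y. H. J. Lam and Y. Qin, On Siegel's problem and Dwork's conjecture for $G$-functions, preprint, 2025.

\bibitem{Gri} P. Griffiths, Periods of integrals on algebraic manifolds, III, \emph{Publ. Math. IH\'ES} 38 (1970), 125--180.

\bibitem{Hel} H. Helling, Bestimmung der Kommensurabilit\"atsklasse der Hilbertschen Modulgruppe, \emph{Math. Z.} 92 (1966), 269--280.

\bibitem{vHV} M. van Hoeij and R. Vidunas, Belyi functions for hyperbolic hypergeometric-to-Heun transformations, \emph{J. Algebra} 441 (2015), 609--659.

\bibitem{vHY} M. van Hoeij and Q. Yuan, Finding all Bessel type solutions for linear differential equations with rational function coefficients, \emph{Proc. ISSAC 2010}, 37--44.

\bibitem{HI} E. Hrushovski and M. Itai, On model complete differential fields, \emph{Trans. Amer. Math. Soc.} 355 (2003), 4267--4296.

\bibitem{IvH} E. Imamoglu and M. van Hoeij, Computing hypergeometric solutions of second order linear differential equations using quotients of formal solutions and integral bases, \emph{J. Symbolic Comput.} 83 (2017), 254--271.

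\bibitem{KaESDE} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.

\bibitem{KaRLS} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton, 1996.

\bibitem{Kov} J. Kovacic, An algorithm for solving second order linear homogeneous differential equations, \emph{J. Symbolic Comput.} 2 (1986), 3--43.

\bibitem{LMR} D. D. Long, C. Maclachlan and A. W. Reid, Arithmetic Fuchsian groups of genus zero, \emph{Pure Appl. Math. Q.} 2 (2006), 569--599.

\bibitem{Maier} R. S. Maier, On reducing the Heun equation to the hypergeometric equation, \emph{J. Differential Equations} 213 (2005), 171--203.

\bibitem{SMo} S. Mochizuki, Correspondences on curves, \emph{J. Pure Appl. Algebra} 131 (1998), 227--244.

\bibitem{TMo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340, 2011.

\bibitem{vdPS} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

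\bibitem{Sab} C. Sabbah, Harmonic metrics and connections with irregular singularities, \emph{Ann. Inst. Fourier} 49 (1999), 1265--1291.

\bibitem{Ser} J.-P. Serre, \emph{Algebraic groups and class fields}, Springer, 1988.

\bibitem{Sim90} C. Simpson, Harmonic bundles on noncompact curves, \emph{J. Amer. Math. Soc.} 3 (1990), 713--770.

\bibitem{Sim93} C. Simpson, Subspaces of moduli spaces of rank one local systems, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 361--401.

\bibitem{Si81} M. F. Singer, Liouvillian solutions of $n$-th order homogeneous linear differential equations, \emph{Amer. J. Math.} 103 (1981), 661--682.

\bibitem{Si85} M. F. Singer, Solving homogeneous linear differential equations in terms of second order linear differential equations, \emph{Amer. J. Math.} 107 (1985), 663--696.

\bibitem{Tak} K. Takeuchi, Arithmetic triangle groups, \emph{J. Math. Soc. Japan} 29 (1977), 91--106.

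\bibitem{VF} R. Vidunas and G. Filipuk, A classification of coverings yielding Heun-to-hypergeometric reductions, arXiv:1204.2730.

\end{thebibliography}

\end{document}
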